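# Steady states of a Lennard-Jones fluid heated at its boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** A fluid held between walls at different temperatures is expected to settle into a unique heat-conducting state. For interacting particles, the known proofs need either special repulsive forces or a thermostat that acts on every particle at all times. We consider particles in dimension $d\ge2$ interacting through an analytic pair potential with a repulsive core, such as the Lennard-Jones potential. They are coupled to Langevin reservoirs only in an arbitrarily thin layer along the wall. For any number of particles and any temperature profile, we prove that there is exactly one absolutely continuous stationary state. It attracts every initial condition whose trajectory meets the layer.

The noise vanishes on an open subset of phase space, and this set may contain trapped orbits. We show that the steady state nevertheless mixes at rate $t^{-d+o(1)}$, and that this exponent is optimal for a Lennard-Jones fluid in a large container. We also prove that heat flows from hot to cold at a strictly positive rate and, for $d\ge3$, identify the image of the covariance matrix of the heat currents.

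## 1. Introduction

This paper concerns the long-time behaviour of $N\ge2$ particles in a bounded domain $\Omega\subset\mathbb R^d$, $d\ge2$, which move according to
$$
dq_i=p_i\,dt,\qquad dp_i=-\nabla_{q_i}U(q)\,dt-\gamma(q_i)p_i\,dt+\sqrt{2\gamma(q_i)T(q_i)}\,dB_i, \tag{1.1}
$$
where the $B_i$ are independent Brownian motions and
$$
U(q)=\sum_i u(q_i)+\sum_{i<j}\varphi(|q_i-q_j|).
$$
The potential $u$ represents the wall, and the main example of an interaction is $\varphi(r)=r^{-12}-r^{-6}$. The friction $\gamma$ may vanish outside a thin layer along $\partial\Omega$, so that the motion in the bulk is Hamiltonian. When the temperature $T$ is not constant, there is no explicit stationary state. We show that one exists, that it is unique among absolutely continuous measures, and that the system converges to it.

These are the first questions to be answered about any microscopic model of heat conduction; see the survey [BLR]. They are well understood for large classes of oscillator chains and networks [EPR1, CEHR], in which certain particles are permanently attached to the reservoirs. Gases whose particles are thermalized on hitting the wall were studied in [GLP], and the three questions were answered in [GKI] for a class of long-range repulsive potentials. Lennard-Jones and Coulomb interactions are treated in [CG, HM, LM], but with friction and noise acting everywhere at a single temperature. Kinetic equations with locally vanishing friction are studied in [DHHM], with a known equilibrium and under a geometric control condition. Localized white noise has recently been handled for parabolic PDEs [LXZ, Zh], where the dissipation acts everywhere and the noise never switches off. To our knowledge, even the existence of a steady state was open for a boundary-driven fluid whose interaction has both a singular core and an attractive tail.

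The difficulty is that the particles can condense into a droplet, which feels no noise while it drifts through the bulk. A droplet with zero total momentum may stay there forever. An energy bound is therefore not enough, since the stationary measure it produces might be carried by these trapped orbits.

We overcome this with an idea of Hairer and Pardoux [HP], who homogenized periodic diffusions whose noise may vanish on an open set. They observed that Hörmander's condition is needed only on some set $V$, provided that one controls the derivative of the flow until the process is well inside $V$. We apply this principle to the time-reversed flow and its Jacobian determinant, and obtain a pointwise bound on the density. Their hypotheses fail here, since $V$ need not be accessible. However, phase volume changes only while friction acts, and during that time the total momentum diffuses. Lemma 2.5 shows that the second effect dominates the first. A second idea from [HP], that a vanishing variance forces a rigid identity on the corrector, is used to study heat transport.

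Our results concern the reservoirs in (1.1). They do not cover hard spheres, instantaneous thermalization at the wall, or partly insulated walls. The constants depend on $N$, so we make no claim about Fourier's law.

The assumptions and the main estimates are in Section 2. Section 3 constructs the steady state, and Section 4 determines its rate of mixing. Section 5 deals with heat transport, and Section 6 collects examples.

## 2. Assumptions and preliminary results

The following assumptions are in force throughout. We write $h(x)$ for the distance from $x$ to $\partial\Omega$.

**Assumption H.1.** The function $\varphi$ is real analytic on $(0,\infty)$. For some $a>0$, $r^{a+1}\varphi'(r)$ has a finite negative limit as $r\to0$.

**Assumption H.2.** The domain $\Omega$ is bounded, connected and smooth, and $u\in C^\infty(\Omega)$. Near $\partial\Omega$ one has $u=u_0(h)$ where, for some $b>0$, $r^{b+1}u_0'(r)$ has a finite negative limit as $r\to0$.

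**Assumption H.3.** The functions $\sqrt\gamma\ge0$ and $T>0$ are smooth on $\overline\Omega$, and $\gamma>0$ on the closure in $\overline\Omega$ of $\{\nabla u\ne0\}$.

Thus the wall exerts its force only within the layer $O=\{x\in\Omega:\gamma(x)>0\}$. Fix a compact neighbourhood $\Lambda$, relative to $\overline\Omega$, of the closure of $\{\nabla u\neq0\}$, on which $\gamma\ge\gamma_0>0$.

The phase space is $\mathcal X=\{(q,p)\in\Omega^N\times\mathbb R^{dN}: q_i\ne q_j\text{ for }i\neq j\}$. We add a constant to $U$ so that $U\ge1$. The energy $H=|p|^2/2+U$ has compact sublevel sets in $\mathcal X$. We write $\gamma_i=\gamma(q_i)$, $T_i=T(q_i)$, $\partial_i=\nabla_{p_i}$, $\Delta_i=\Delta_{p_i}$, and
$$
\Gamma=\sum_i\gamma_i,\quad \Gamma'=\sum_i\gamma_iT_i,\quad D=\sum_i\gamma_i|p_i|^2,\quad \bar q=\sum_iq_i,\quad \bar p=\sum_ip_i .
$$
The Hamiltonian vector field $X=p\cdot\nabla_q-\nabla U\cdot\nabla_p$ satisfies
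$$
X\bar q=\bar p,\qquad X\bar p=0\ \text{ on }\{\Gamma<\gamma_0\}. \tag{2.1}
$$
The letters $c,C$ denote positive constants that may change from line to line. The total variation distance $\|\cdot\|_{TV}$ is the supremum over Borel sets.

We use three diffusions, with generators
$$
\begin{aligned}
L&=X+\sum_i\gamma_i(T_i\Delta_i-p_i\cdot\partial_i),\\
L'&=X+\sum_i\gamma_iT_i(\Delta_i-p_i\cdot\partial_i),\\
\tilde L&=-X+\sum_i\gamma_i(T_i\Delta_i+p_i\cdot\partial_i).
\end{aligned}
$$
Each generator maps $H$ to a function bounded above by $CH$, so none of these diffusions explodes. The first is the solution $Z_t$ of (1.1), with semigroup $P_t$. The second has semigroup $P'_t$, and the third is denoted by $\tilde Z_t$.

The formal adjoint of $L$ is $L^*=\tilde L+d\,\Gamma$. Accordingly, densities evolve by
$$
P_t^*g(z)=\mathbf E_z\big(J_t\,g(\tilde Z_t)\big),\qquad J_t=\exp\Big(d\int_0^t\Gamma(\tilde Z_s)\,ds\Big), \tag{2.2}
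$$
where $J_t$ is the Jacobian determinant of the flow of $\tilde Z$. Indeed, this duality is classical for smooth compactly supported coefficients, also when the same bounded potential is subtracted from both generators. Cut off the coefficients outside $\{H\le n+1\}$, let the potential increase to infinity outside $\{H\le n\}$, and then let $n\to\infty$. Monotone convergence gives (2.2).

By Girsanov's theorem, $P_t(z,\cdot)$ and $P'_t(z,\cdot)$ are equivalent. The finite measure $e^{-H}dz$ is invariant for $P'_t$: since $L'^*e^{-H}=0$, the analogue of (2.2) gives $P_t'^*e^{-H}\le e^{-H}$, and both sides have the same integral.

The noise vanishes identically outside the open set
$$
V=\{\Gamma>0\}.
$$
Inside $V$, one particle in the layer suffices to spread it to all the others.

**Lemma 2.1.** *The set $V$ is connected. The operators $L,L',\tilde L$ and their formal adjoints satisfy the parabolic Hörmander condition at every point of $V$.*

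*Proof.* The sets $\{q\in\Omega^N:q_i\in O'\}$, with $O'$ a component of $O$, are connected, and any two of them with different indices $i$ intersect. Their union stays connected when the collision set, which has codimension $d\ge2$, is removed. Hence $V$ is connected.

Consider a point at which, say, $\gamma(q_1)>0$, and let $X_0$ be the drift of one of the operators. Let $\mathcal M$ be the module, over smooth functions near that point, generated by the noise fields and their iterated brackets with each other and with $X_0$. It is stable under brackets with $X_0$ and with its own elements.

The module $\mathcal M$ contains the components of $\partial_1$ and, after one bracket with $X_0$, those of $\nabla_{q_1}$. Bracketing $X_0$ repeatedly with the latter shows that it contains
$$
\sum_{j\ge2}\big(\partial_{q_1}^\alpha\nabla_{q_j}U\big)\cdot\partial_j,\qquad|\alpha|\ge1 .
$$
Suppose that $(\xi_j)_{j\ge2}$ is orthogonal to all these vectors at our point. Then every derivative of
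$$
x\mapsto\sum_{j\ge2}\xi_j\cdot\nabla_x\varphi(|x-q_j|)
$$
vanishes at $x=q_1$. This function is analytic on the connected set $\mathbb R^d\setminus\{q_2,\dots,q_N\}$, so it is constant. By H.1 it is unbounded near $q_j$ unless $\xi_j=0$. Hence $\mathcal M$ contains every $\partial_j$ near our point, and one more bracket with $X_0$ gives every $\nabla_{q_j}$. ∎

Let $\mathcal L$ be any of these operators. By Hörmander's theorem [Hö], both $\mathcal L$ and $\partial_t-\mathcal L$ are hypoelliptic over $V$. In particular, for $t>0$, the restrictions to $V$ of the transition probabilities of all three diffusions have densities. If $K\subset V$ is compact and $V'\Subset V$ is an open neighbourhood of $K$, the closed graph theorem gives
$$
\sup_K\big(|v(t)|+|\nabla v(t)|\big)\le C\int_{t-1}^{t+1}\!\!\int_{V'}|v|\qquad\text{whenever }\partial_tv=\mathcal Lv, \tag{2.3}
$$
with $C$ independent of $t$ and $v$.

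Let $\mathcal T$ be the *trapped set*, consisting of the points whose forward Hamiltonian orbit never meets $V$.

**Lemma 2.2.** *The set $\mathcal T$ is contained in $\{\bar p=0\}$, and so has Lebesgue measure zero. The diffusions generated by $L$ and $L'$ follow the Hamiltonian flow when started in $\mathcal T$. Otherwise they enter $V$ almost surely.*

*Proof.* On a trapped orbit, (2.1) gives $\bar q(t)=\bar q(0)+t\bar p$, and $\bar q$ is bounded. The other assertions follow from pathwise uniqueness, since the equations are Hamiltonian until $V$ is entered. ∎

We now turn to the two regions where mass could accumulate: high energies, and the vicinity of $\mathcal T$. The first is handled by a virial inequality. The construction by clusters is in the spirit of Graf's vector field in scattering theory [Gr].

**Lemma 2.3.** *There is a smooth vector field $Y$ on $\overline\Omega^N$ such that $G=Y(q)\cdot p$ satisfies*
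$$
XG\ge cH-CD-C .
$$

*Proof.* We have $XG=\langle p,(\nabla Y)p\rangle-Y\cdot\nabla U$. Put
$$
S=\sum_ih(q_i)^{-b}+\sum_{i<j}|q_i-q_j|^{-a},
$$
so that $U\le C(S+1)$. Let $S_\Lambda$ be the same expression, with the second sum restricted to pairs having at least one particle in $\Lambda$.

For $x\in\Lambda$, choose a smooth vector field $v_x$ near $x$ with $\nabla v_x(x)=I$. If $x\in\partial\Omega$, we also require $v_x\cdot\nabla h=h$. The Euler field of a chart centred at $x$, having the signed distance to $\partial\Omega$ as a coordinate, has both properties. For $x\notin\Lambda$, put $v_x=0$.

Given $q^*\in\overline\Omega^N$, consider the field with components $Y_i(q)=v_{q_i^*}(q_i)$. On a small enough neighbourhood of $q^*$ the following hold.

- If $q_i^*\in\Lambda$, then $\gamma_i\ge\gamma_0/2$. If $q_i^*\notin\Lambda$, then $q_i\notin\Lambda$.
- Pairs with $q_i^*\ne q_j^*$ stay apart, and particles with $q_i^*\notin\partial\Omega$ stay away from the wall.
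- If $q_i^*=q_j^*\in\Lambda$, then $(Y_i-Y_j)\cdot(q_i-q_j)\ge\frac12|q_i-q_j|^2$.

By H.1 and H.2, it follows that $-Y\cdot\nabla U\ge cS_\Lambda-C$ on this neighbourhood. This inequality is preserved by convex combinations. A finite partition of unity therefore gives a global field $Y^1$ satisfying it. Since $Y^1_i$ is supported in $\{\gamma_i\ge\gamma_0/2\}$, we also have $|\langle p,(\nabla Y^1)p\rangle|\le C\sqrt D\,|p|$.

Next let $Y_i^0=\zeta(q_i)q_i$, where $\zeta\in C_c^\infty(\Omega)$ equals $1$ on $\Omega\setminus\Lambda$. Then
$$
\langle p,(\nabla Y^0)p\rangle\ge|p|^2-CD,\qquad -Y^0\cdot\nabla U\ge cS-CS_\Lambda-C .
$$
Take $Y=Y^0+MY^1$ with $M$ large, and apply Young's inequality to $\sqrt D\,|p|$. ∎

Near $\mathcal T$ we use the following elementary fact.

**Lemma 2.4.** *For every $A>0$ there exist $n\ge1$ and $\kappa\in(0,\gamma_0)$ such that, whenever $\Gamma<\kappa$,*
$$
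A\Gamma-n\Gamma'\cos(nx)-x\tanh x\le0\qquad\text{for all }x\in\mathbb R .
$$

*Proof.* Choose $n$ with $nT_{\min}\ge2A$, which settles the case $|nx|\le1$. Then choose $\kappa$ with $(A+nT_{\max})\kappa\le n^{-1}\tanh(1/n)$. ∎

The next lemma replaces the assumption made in [HP] on the derivative of the flow. It says that $J_t\Phi(\tilde Z_t)$ is a supermartingale until a compact subset of $V$ is reached.

**Lemma 2.5.** *Let $0<\theta<1/T_{\max}$. There exist $R,\kappa>0$, with $\kappa<\gamma_0$, and smooth functions $F_\pm=H+O(\sqrt H)$ such that, outside the compact set*
$$
\mathcal C=\{H\le2R,\ \Gamma\ge\kappa\}\subset V,
$$
*the functions $F_+$ and $\Phi=e^{-\theta F_-}$ satisfy*
$$
LF_+\le-\Gamma-cH\,\mathbf 1_{\{H\ge R\}},\qquad L^*\Phi\le0 .
$$

*Proof.* Let $\eta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. By Lemma 2.3 there is $R_0\ge1$ such that $XG\ge cH-CD$ when $H\ge R_0$. Put $\chi=1-\eta(H/R_0)$ and $\omega=\eta(H/R)$. With $\bar q^1,\bar p^1$ denoting first coordinates, define
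$$
F_\pm=H-\varepsilon\chi G+\omega\Big(\pm\frac{\cos(n\bar p^1)}n-\bar q^1\tanh\bar p^1\Big).
$$
Uniformly in $\varepsilon\le1$ and $n,R\ge1$,
$$
\partial_iF_\pm=p_i+O(1),\qquad \Delta_iF_\pm=\mp n\omega\cos(n\bar p^1)+O(1). \tag{2.4}
$$
Since $XH=0$ and $\kappa<\gamma_0$, (2.1) shows that outside $\mathcal C$
$$
XF_\pm\le-\varepsilon c\chi H+\varepsilon CD-\omega\,\bar p^1\tanh\bar p^1 . \tag{2.5}
$$

A direct computation gives
$$
\frac{L^*\Phi}{\theta\Phi}=XF_-+\sum_i\gamma_i\big(\theta T_i|\partial_iF_-|^2-p_i\cdot\partial_iF_--T_i\Delta_iF_-\big)+\frac d\theta\,\Gamma .
$$
By (2.4) and Young's inequality, both this expression and $LF_+$ are at most
$$
XF_\pm-\tfrac12(1-\theta T_{\max})D+C_1\Gamma-n\omega\Gamma'\cos(n\bar p^1),
$$
where $C_1$ does not depend on $\varepsilon,n,R$. Fix $\varepsilon$ so small that the term $\varepsilon CD$ in (2.5) is absorbed. Outside $\mathcal C$, both expressions are then at most
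$$
-c_1\chi H+C_1\Gamma-\omega\big(n\Gamma'\cos(n\bar p^1)+\bar p^1\tanh\bar p^1\big). \tag{2.6}
$$

Take $n$ and $\kappa$ from Lemma 2.4 with $A=C_1+1$. Finally take $R\ge2R_0$ with $c_1R\ge2(C_1+1+nT_{\max})\sup\Gamma$. If $H\ge R$, then (2.6) is at most $-\Gamma-c_1H/2$. If $H<R$ and $\Gamma<\kappa$, then $\omega=1$ and (2.6) is at most $-\Gamma$. ∎

## 3. The existence and uniqueness result

**Theorem 3.1.** *Equation (1.1) has exactly one absolutely continuous stationary probability measure $\mu=\rho\,dz$. Its density satisfies*
$$
0<\rho\le C_\theta\,e^{-\theta H}\quad\text{a.e.,}\qquad\text{for every }\theta<1/T_{\max}.
$$
*For every $z\notin\mathcal T$, one has $\|P_t(z,\cdot)-\mu\|_{TV}\to0$ as $t\to\infty$. Consequently, every stationary probability measure is a convex combination of $\mu$ and a measure carried by $\mathcal T$.*

*Proof.* **Existence.** Let $g$ be a continuous, compactly supported probability density, and put $\rho_t=P_t^*g$. By (2.2), $\rho_t(z)$ is jointly continuous and is bounded for $t\le2$. It solves $\partial_t\rho_t=L^*\rho_t$ in the sense of distributions and has mass one. By (2.3), it is therefore bounded on $\mathcal C$, uniformly in $t\ge0$.

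Choose $M$ such that $g\le M\Phi$ everywhere and $\rho_t\le M\Phi$ on $\mathcal C$ for all $t$. Let $\tau$ be the minimum of $t$ and the entrance time of $\tilde Z$ into $\mathcal C$. The strong Markov property and Lemma 2.5 give
$$
\rho_t(z)=\mathbf E_z\big(J_\tau\,\rho_{t-\tau}(\tilde Z_\tau)\big)\le M\,\mathbf E_z\big(J_\tau\Phi(\tilde Z_\tau)\big)\le M\Phi(z).
$$
Since $\Phi$ is integrable, the time averages of $\rho_t$ are relatively weakly compact in $L^1$. Any limit point as $t\to\infty$ is a stationary density bounded by $M\Phi$. As $F_-=H+O(\sqrt H)$ and $\theta$ is arbitrary, the stated upper bound follows once uniqueness is known.

**Uniqueness.** We compare with the equilibrium dynamics, as in [Ha, CEHR]. Let $\rho$ be any stationary density, and put $E=\{\rho>0\}$. Then $P_t(z,E)=1$ for almost every $z\in E$, and the same holds for $P'_t$. Thus $P'_t\mathbf 1_E\ge\mathbf 1_E$ a.e. Integrating against $e^{-H}$ shows that equality holds.

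It follows that $L'\mathbf 1_E=0$ in the sense of distributions. By Lemma 2.1, $\mathbf 1_E$ is a.e. constant on $V$. Let $E'$ be whichever of $E$ and its complement contains almost all of $V$.

For $z\notin\mathcal T$, Lemma 2.2 provides a rational $t>0$ with $P'_t(z,V)>0$. This measure has a density on $V$, so $P'_t(z,E')>0$. Since $P'_t\mathbf 1_{E'}=\mathbf 1_{E'}$ a.e., the set $E'$ has full measure, and must be $E$.

Every stationary density is therefore positive a.e. If $\rho_1\neq\rho_2$ were two of them, the normalization of $(\rho_1-\rho_2)^+$ would be a third one, vanishing on a set of positive measure.

**Convergence.** We use the following theorem of Pichór and Rudnicki [PR]. Suppose that a strongly continuous Markov semigroup on $L^1$ has a unique invariant density, that this density is positive a.e., and that one operator of the semigroup dominates a nonzero positive integral operator. Then every density converges in $L^1$ to the invariant one.

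Here strong continuity follows from (2.2) and Scheffé's lemma. The densities of $P_1(z,\cdot)$ on $V$ provide the integral operator. Hence every absolutely continuous initial law converges to $\mu$.

If $z\in V$, the absolutely continuous part of $P_s(z,\cdot)$ has mass at least $P_s(z,V)$, which tends to $1$ as $s\to0$. This proves convergence from $z$. For general $z\notin\mathcal T$, apply the strong Markov property at the entrance time into $\{\Gamma\ge1/k\}$, and let $k\to\infty$ using Lemma 2.2. ∎

The same representation gives a lower bound, which will be needed in Sections 4 and 5.

**Proposition 3.2.** *The density $\rho$ is smooth and strictly positive on $V$. Its essential infimum over any sublevel set of $H$ is positive.*

*Proof.* Smoothness follows from Lemma 2.1. The functions $\rho_t$ above converge to $\rho$ in $L^1$ and, by (2.3), locally uniformly on $V$. Let $K\subset V$ be compact, and let $\tau_K$ be the entrance time of $\tilde Z$ into $K$. Since $J\ge1$,
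$$
\rho_t(z)\ge\mathbf E_z\big(\rho_{t-\tau_K}(\tilde Z_{\tau_K})\,;\,\tau_K\le t/2\big).
$$
Hence, for every $z\in V$ and for almost every $z\in\mathcal X$,
$$
\rho(z)\ge\mathbf P_z(\tau_K<\infty)\,\min_K\rho . \tag{3.1}
$$
If $z\in V$, the law of $\tilde Z_s$ has a nonzero density on $V$ for small $s$. It therefore charges a compact subset of $V\cap\{\rho>0\}$, and (3.1) gives $\rho(z)>0$.

Now fix $H_0\ge1$, and let $H(z)\le H_0$ and $\bar p(z)\ne0$. Consider
$$
f=\log H+n^{-1}\cos(n\bar p^1)+\bar q^1\tanh\bar p^1 .
$$
We have $|f-\log H|\le C_0$, with $C_0$ independent of $n\ge1$. Fix $H_1$ with $\log H_1\ge2(\log H_0+2C_0)$. On $\{H\le H_1,\ \Gamma<\gamma_0\}$,
$$
\tilde Lf\le C\Gamma-n\Gamma'\cos(n\bar p^1)-\bar p^1\tanh\bar p^1,
$$
with $C$ independent of $n$. By Lemma 2.4, we can choose $n$ and $\kappa'<\gamma_0$ so that $\tilde Lf\le-\Gamma$ on $\{H<H_1,\ \Gamma<\kappa'\}$. If $\sigma$ is the exit time from this set, Itô's formula gives
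$$
\mathbf P_z\big(\sigma<\infty,\ H(\tilde Z_\sigma)=H_1\big)\le\tfrac12,\qquad \mathbf E_z\int_0^\sigma\Gamma\,dt<\infty .
$$

Before time $\sigma$, and in the clock $2\int\Gamma'dt$, the process $\bar p$ is a $d$-dimensional Brownian motion with bounded drift. On $\{\sigma=\infty\}$ this clock stops at a finite value, so $\bar p$ converges. Its limit is zero, because $d\bar q=-\bar p\,dt$ and $\bar q$ is bounded. But for $d\ge2$, such a Brownian motion almost surely does not reach the origin. Hence $\sigma<\infty$ almost surely.

It remains to apply (3.1) with $K=\{H\le H_1,\ \Gamma\ge\kappa'\}$. ∎

## 4. Characterization of the rate of mixing

### 4.1 Statements of the results

We measure the loss of memory in the steady state by
$$
\beta(t)=\int\|P_t(z,\cdot)-\mu\|_{TV}\,\mu(dz).
$$

**Theorem 4.1.** *For every $\alpha<d$, one has $\beta(t)\le C_\alpha t^{-\alpha}$ for $t\ge1$.*

Call $\varphi$ *binding* if it is negative for large $r$ and tends to zero at infinity. For such potentials the exponent $d$ is optimal.

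**Theorem 4.2.** *If $\varphi$ is binding, there is $\ell=\ell(\varphi,N,d)$ with the following property. If $\Omega\setminus O$ contains a ball of radius $\ell$, then $\beta(t)\ge ct^{-d}$ for $t\ge1$.*

Without trapping, convergence is much faster.

**Theorem 4.3.** *The set $\mathcal T$ is empty if and only if there are $c,C>0$ such that*
$$
\|P_t(z,\cdot)-\mu\|_{TV}\le CH(z)e^{-ct}\qquad\text{for all }z\in\mathcal X,\ t\ge0 .
$$

**Remark 4.4.** The exponent $d$ also governs a single free particle between diffusely reflecting walls; see [BF] and the references there. In Theorem 4.2, the role of that particle is played by the whole droplet.

### 4.2 Proofs of the results

By Theorem 3.1, the set $\mathcal X\setminus\mathcal T$ is absorbing, and the chain $(Z_k)_{k\in\mathbb N}$ is $\mu$-irreducible on it. By [MT, Theorem 5.2.2], there are a set $\Sigma$ with $\mu(\Sigma)>0$, an integer $k_0$ and a probability measure $\nu$ such that
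$$
P_{k_0}(z,\cdot)\ge c\,\nu\qquad\text{for }z\in\Sigma. \tag{4.1}
$$
By (2.3), the functions $P_t\mathbf 1_\Sigma$, $t\ge2$, are equicontinuous on every compact $K\subset V$. Indeed, the bound (2.3) holds for $P_tf$ uniformly over continuous $f$ with $|f|\le1$, and so controls total variation. Since these functions converge pointwise on $V$, there is $t_K$ such that
$$
\inf_{z\in K}P_t(z,\Sigma)\ge\mu(\Sigma)/2\qquad\text{for }t\ge t_K. \tag{4.2}
$$

Fix $\theta$ in Lemma 2.5, and let $\tau$ now denote the entrance time of $Z$ into $\mathcal C$. We first show that the process can avoid $\mathcal C$ for long only if its total momentum is small.

**Lemma 4.5.** *For every $\delta\in(0,1)$ there is $C$ such that, for all $\varepsilon\in(0,1)$ and $z\in\mathcal X$,*
$$
\mathbf E_z\int_0^\tau\mathbf 1_{\{|\bar p|\ge\varepsilon\}}\,dt\le C\varepsilon^{-1-\delta}H(z).
$$

*Proof.* Put $s=(|\bar p|^2+\varepsilon^2)^{1/2}$ and $m=\varepsilon^{-1-\delta}s^\delta$, so that $m\ge1/s$. Since $d\ge2$,
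$$
\Delta_im=\delta\Big(d+(\delta-2)\frac{|\bar p|^2}{s^2}\Big)\frac m{s^2}\ge\delta^2\frac m{s^2}.
$$
For $A$ large, independently of $\varepsilon$, the function $w=-\bar q\cdot\bar p/s^2-Am$ therefore satisfies
$$
|w|\le Cm,\qquad|\partial_iw|\le Cm/s,\qquad\Delta_iw\le-m/s^2 .
$$
Moreover, $Xw=-|\bar p|^2/s^2$ on $\{\Gamma<\gamma_0\}$.

Let $\omega$ be the cutoff from the proof of Lemma 2.5. On its support, $p$ is bounded and $m\le C\varepsilon^{-1-\delta}$. Outside $\mathcal C$ we obtain
$$
\begin{aligned}
L(\omega^2w)&\le-\tfrac12\omega^2\mathbf 1_{\{|\bar p|\ge\varepsilon\}}+\Gamma m\Big(-T_{\min}\frac{\omega^2}{s^2}+C\frac\omega s+C\Big)\\
&\le-\tfrac12\omega^2\mathbf 1_{\{|\bar p|\ge\varepsilon\}}+C\varepsilon^{-1-\delta}\,\Gamma .
\end{aligned}
$$
By Lemma 2.5, for $M$ large the function $W=2\omega^2w+M\varepsilon^{-1-\delta}F_+$ satisfies $LW\le-\mathbf 1_{\{|\bar p|\ge\varepsilon\}}$ outside $\mathcal C$. Since $-C\le\varepsilon^{1+\delta}W\le CH$, Itô's formula gives the claim. ∎

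*Proof of Theorem 4.1.* We first show that
$$
\mathbf P_\mu(\tau>t)\le C_\alpha t^{-\alpha}\qquad\text{for every }\alpha<d. \tag{4.3}
$$
Fix a small $\delta>0$, and put $\varepsilon=t^{-1+4\delta}$. Let $\tau'$ be the minimum of $\tau$ and the first time at which $H\ge t^\delta$. We have $Le^{\theta H}\le Ce^{\theta H}$, and $e^{\theta H}\in L^1(\mu)$ by Theorem 3.1. The maximal inequality on unit time intervals therefore gives
$$
\mathbf P_\mu\Big(\sup_{[0,t]}H\ge t^\delta\Big)\le Ct\,e^{-\theta t^\delta}.
$$

By Lemma 4.5, the time spent in $\{|\bar p|\ge\varepsilon\}$ before $\tau'$ has expectation at most $Ct^{1-2\delta}$, from every starting point. By the strong Markov property, it exceeds $2jCt^{1-2\delta}$ with probability at most $2^{-j}$. In particular, it exceeds $t/2$ with probability at most $Ce^{-ct^{2\delta}}$.

Outside these two events, $\tau>t$ forces the process to spend at least half of $[0,t]$ in $\{|\bar p|<\varepsilon\}$. By stationarity and the upper bound on $\rho$, this has probability at most
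$$
2\mu(|\bar p|<\varepsilon)\le C\varepsilon^d.
$$
This proves (4.3).

Now apply Nummelin's splitting [MT, Chapter 5] to the chain $(Z_{k_0k})_{k\in\mathbb N}$, using (4.1). The regeneration times form a renewal sequence, which is aperiodic by Theorem 3.1.

Divide $[0,t]$ into $j=\lceil\log^2t\rceil$ equal blocks, with $t$ large. Suppose that $Z$ visits $\mathcal C$ during the first half of a block. By (4.1) and (4.2), conditionally on the past up to that visit, a regeneration occurs in the block with probability at least $c$. Under $\mathbf P_\mu$, the probability of no regeneration before time $t$ is thus at most
$$
j\,\mathbf P_\mu\big(\tau>t/(2j)\big)+(1-c)^j .
$$
By (4.3), the stationary delay has finite moments of every order $\alpha<d$. The same then holds for the renewal increments.

We conclude with Lindvall's theorem [Li]. Consider two independent renewal sequences with the same aperiodic increment law. If their delays and increments have finite moments of order $\alpha\ge1$, then so does their first common renewal time. Coupling two independent stationary copies of $Z$ at that time gives $\beta(t)\le Ct^{-\alpha}$. ∎

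*Proof of Theorem 4.2.* Let $e_k$ be the infimum of the interaction energy of $k$ particles in $\mathbb R^d$, and put $e_k^*=\min_{0<j<k}(e_j+e_{k-j})$.

A configuration of large diameter splits into two distant groups, so its energy is at least $e_k^*-o(1)$. If minimizers exist for fewer than $k$ particles, placing two of them far apart shows that $e_k<e_k^*$, and a minimizer then exists for $k$ particles. By induction, $e_N<e_N^*$. Fix $e\in(e_N,e_N^*)$. Configurations of energy below $e$ have diameter at most some $\ell_0$, and we put $\ell=\ell_0+3$.

Consider the states whose centre of mass lies within distance $1$ of the centre of the ball, and for which
$$
\frac12\sum_i\Big|p_i-\frac{\bar p}N\Big|^2+\sum_{i<j}\varphi(|q_i-q_j|)<e,\qquad|\bar p|\le\frac1t .
$$
They have bounded energy and form a set of Lebesgue measure $ct^{-d}$. By Proposition 3.2, this set has $\mu$-measure at least $ct^{-d}$.

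Both displayed quantities are conserved while the particles stay in the ball. The particles therefore stay there until time $t$. For these states $P_t(z,\cdot)$ is a Dirac mass, at distance $1$ from $\mu$. ∎

*Proof of Theorem 4.3.* The bound fails for $z\in\mathcal T$, since $P_t(z,\cdot)$ is then a Dirac mass.

Suppose that $\mathcal T$ is empty. For each $z$ there are a time $t_z$ and an open set $V_z\Subset V$ with $P_{t_z}(z,V_z)>0$. By the Feller property, a positive lower bound persists near $z$. Compactness, (4.2) and (4.1) then show that, on any sublevel set of $H$, one has $P_t(z,\cdot)\ge c\nu$ for all large $t$.

Lemma 2.5 also gives $LF_+\le C-cF_+$ on $\mathcal X$. These are the minorization and drift conditions of Harris's theorem [MT, Chapter 15], which yields the bound. ∎

## 5. Heat transport in the steady state

For $\xi\in C^\infty(\overline\Omega)$, the heat received from the reservoirs, weighted by $\xi$, is
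$$
Q_t(\xi)=\sum_i\int_0^t\xi(q_i)\Big(\gamma_i\big(d\,T_i-|p_i|^2\big)\,ds+\sqrt{2\gamma_iT_i}\,p_i\cdot dB_i\Big).
$$
In particular, $Q_t(1)=H(Z_t)-H(Z_0)$. We write
$$
b_\xi=\sum_i\xi(q_i)\gamma_i\big(d\,T_i-|p_i|^2\big),\qquad j(\xi)=\int b_\xi\,d\mu,
$$
so that $j(\xi)$ is the mean flux.

**Theorem 5.1.** *One has $j(1/T)\le0$, with equality if and only if $T$ is constant on $O$.*

**Theorem 5.2.** *Let $d\ge3$. Under $\mathbf P_\mu$, the variable $t^{-1/2}\big(Q_t(\xi)-t\,j(\xi)\big)$ converges in law to a centred Gaussian. Its variance vanishes if and only if $\xi$ is constant on $O$.*

For oscillator chains, the analogue of Theorem 5.1 is due to [EPR2]. Both theorems rest on the next lemma. It plays the role of the argument in [HP] which tests a degenerate corrector against closed loops. Here infinitesimal loops suffice.

**Lemma 5.3.** *Let $f$ be measurable on $\mathcal X$ and smooth on $V$, and let $\lambda\in\mathbb R$. Suppose that, for each $t$,*
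$$
Q_t(\xi)=\lambda t+f(Z_t)-f(Z_0)\qquad\mathbf P_\mu\text{-a.s.}
$$
*Then $\xi$ is constant on $O$.*

*Proof.* Work on the open set where all the particles lie in $O$. Up to the exit time from a small ball in this set, both sides are continuous in $t$, and Itô's formula applies.

Comparing martingale parts gives $\partial_if=\xi(q_i)p_i$, so that
$$
f=\tfrac12\sum_i\xi(q_i)|p_i|^2+g(q).
$$
Comparing drifts then gives $Xf=-\lambda$, that is,
$$
\frac12\sum_i|p_i|^2\,p_i\cdot\nabla\xi(q_i)+\sum_ip_i\cdot\big(\nabla_{q_i}g-\xi(q_i)\nabla_{q_i}U\big)=-\lambda .
$$
The terms linear in $p$ yield $\nabla_{q_i}g=\xi(q_i)\nabla_{q_i}U$. Equality of mixed derivatives now implies
$$
\big(\xi(q_1)-\xi(q_2)\big)\,\nabla_{q_1}\nabla_{q_2}\varphi(|q_1-q_2|)=0 .
$$
By H.1, the last matrix is nonzero on a dense set of pairs. Hence $\xi$ is constant on $O$. ∎

*Proof of Theorem 5.1.* We use the time-reversal identity of [LS]. By its definition, $\exp Q_t(1/T)$ is the product of $\exp(d\int_0^t\Gamma\,ds)$ and the Girsanov density that reverses the sign of the friction. With $\Pi(q,p)=(q,-p)$, formula (2.2) gives
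$$
\mathbf E_z\big(e^{Q_t(1/T)}\rho(Z_t)\big)=P_t^*(\rho\circ\Pi)(\Pi z).
$$
Integrating with respect to Lebesgue measure, we obtain
$$
\mathbf E_\mu\exp\big(Q_t(1/T)+\log\rho(Z_t)-\log\rho(Z_0)\big)=1 .
$$
The upper bound on $\rho$ shows that $\log\rho\in L^1(\mu)$. Jensen's inequality therefore gives $j(1/T)\le0$.

In the case of equality, the exponent vanishes almost surely. Lemma 5.3 applies with $f=-\log\rho$, which is smooth on $V$ by Proposition 3.2. Conversely, if $T$ is constant on $O$, then $j(1/T)$ is a multiple of $j(1)=0$. ∎

*Proof of Theorem 5.2.* The function $\tilde b=b_\xi-j(\xi)$ has moments of all orders under $\mu$. Truncating it at height $t^\delta$ gives
$$
\|P_t\tilde b\|_{L^2(\mu)}\le2t^\delta\beta(t)^{1/2}+2\big\|\tilde b\,\mathbf 1_{\{|\tilde b|>t^\delta\}}\big\|_{L^2(\mu)} .
$$
For $d\ge3$ and $\delta$ small, this is integrable at infinity by Theorem 4.1.

The corrector $\hat b=\int_0^\infty P_t\tilde b\,dt$ thus belongs to $L^2(\mu)$, and is locally integrable by Proposition 3.2. It solves $L\hat b=-\tilde b$ in the sense of distributions, so it is smooth on $V$. The process
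$$
M_t=Q_t(\xi)-t\,j(\xi)+\hat b(Z_t)-\hat b(Z_0)
$$
is a square integrable martingale with stationary ergodic increments. The martingale central limit theorem gives the convergence, with variance $\mathbf E_\mu M_1^2$.

If this variance is zero, Lemma 5.3 applies. Conversely, if $\xi$ is constant on $O$, then $Q_t(\xi)$ is a multiple of $H(Z_t)-H(Z_0)$, which is bounded in $L^2$. ∎

**Corollary 5.4.** *Let $d\ge3$, and suppose that $O$ consists of $k$ reservoirs with disjoint closures. The limiting covariance matrix of the $k$ heat currents has image $\{x\in\mathbb R^k:x_1+\dots+x_k=0\}$.*

*Proof.* Apply Theorem 5.2 to functions $\xi$ that are constant on each reservoir. The kernel of the covariance matrix is then seen to be spanned by $(1,\dots,1)$. ∎

## 6. Examples and counterexamples

Our first example is a Lennard-Jones fluid between two concentric spheres in $\mathbb R^3$. Let the two spheres be lined with thin layers at temperatures $T_1>T_2$. For every $N\ge2$, there is a unique absolutely continuous steady state. The mean fluxes into the fluid satisfy
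$$
j_1+j_2=0,\qquad j_1/T_1+j_2/T_2<0,
$$
so that $j_1>0$. The transferred heat has Gaussian fluctuations of positive variance. If the gap between the layers is wide enough, then $\beta(t)=t^{-3+o(1)}$.

Our second example shows that compressing the fluid changes the rate. Along a trapped orbit, with $r_{ij}=|q_i-q_j|$,
$$
\frac{d^2}{dt^2}\frac{|q|^2}2=|p|^2-\sum_{i<j}r_{ij}\varphi'(r_{ij}).
$$
Hence $\mathcal T$ is empty whenever the right-hand side has a positive lower bound. This holds for every $N$ if $\varphi'<0$, as for the repulsive Coulomb and Yukawa potentials.

It also holds for any potential with $a>d$, once $N$ is large enough for the given container. Indeed, half of the particles have a neighbour within distance $CN^{-1/d}$, so the right-hand side is at least $cN^{1+a/d}-CN^2$. By Theorem 4.3, a sufficiently compressed Lennard-Jones fluid in $\mathbb R^3$ mixes exponentially fast.

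The restriction to $z\notin\mathcal T$ in Theorem 3.1 is necessary. In the setting of Theorem 4.2, place a minimizing configuration at rest in the middle of the ball. This gives a stationary Dirac mass, whatever the temperature of the walls.

Finally, the last condition in H.3 cannot be dropped. Add to $u$ a well supported in the interior of $\Omega\setminus O$. If the well is deep enough, the set $\{H<\min H+1\}$ does not meet $V$. Every probability density supported in that set and depending only on $H$ is then stationary.
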